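\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

\title{Smooth rational varieties need not be uniformly rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

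\begin{document}

\begin{abstract}
Gromov asked in 1989 whether every point of a smooth rational variety has a Zariski neighbourhood isomorphic to an open subset of affine space. We show that the answer is negative in every dimension $n\ge3$. We write down a smooth rational $n$-fold containing a curve at no point of which any birational map to $\PP^n$ is even regular. The construction works in every characteristic. It gives smooth projective examples in characteristic zero, and in all characteristics for $n=3$. For a general member of our family, the local rings at the points of this curve, with one point omitted, are pairwise non-isomorphic and have no nontrivial automorphisms.
\end{abstract}

\maketitle

\section{Introduction}

We work over an algebraically closed field $\kk$ of arbitrary characteristic. Varieties are irreducible, points are closed, and isomorphisms of rings are $\kk$-linear.

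A variety of dimension $n$ is \emph{uniformly rational} (also called \emph{regular} or \emph{plain}) if each of its points has a Zariski open neighbourhood isomorphic to an open subset of $\Aff^n$. Such a variety is smooth and rational. In his study of algebraic sprays, Gromov \cite[\S3.5, p.~885]{Gr} asked about the converse:
\begin{quote}
\emph{Is every smooth (complete) rational variety uniformly rational?}
\end{quote}
The question is closely tied to algebraic ellipticity. Kaliman and Zaidenberg \cite{KZ} proved that algebraic ellipticity can be checked with Zariski local sprays. With Arzhantsev they then proved that complete uniformly rational varieties are elliptic \cite{AKZ}.

\subsection{Previous results}
The answer is positive for curves and surfaces. Uniform rationality is preserved by blowing up smooth centres \cite{Gr,BHSV,BB}. It holds for smooth toric varieties and for the algebraic small resolutions and the big resolutions of nodal cubic threefolds \cite{BB}. It also holds for smooth rational varieties with a torus action of complexity one \cite{LP}.

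The strongest general results are due to Banecki. He proved that a smooth rational variety is Zariski locally a retract of an open subset of an affine space, and deduced that smooth complex projective rational varieties are algebraically elliptic \cite{Ba1}. He also proved that $X\times\Aff^2$ is uniformly rational for every smooth rational complex variety $X$ \cite{Ba2}.

In the negative direction, Bogomolov and B\"ohning \cite{BB} asked a weaker question for compact Moishezon manifolds bimeromorphic to $\PP^n$: is there, for each point, a bimeromorphic map to $\PP^n$ defined at that point? They found counterexamples, which are not algebraic varieties. A preprint of Karzhemanov \cite{Ka} announces smooth rational varieties that are not uniformly rational in dimensions $n\ge4$. Later papers, for instance \cite{Kow,Ba1}, still treat Gromov's question as open. We have not verified the argument of \cite{Ka} and do not use it.

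\subsection{New results}

\begin{mainthm}\label{A}
For every $n\ge3$ there are a smooth affine rational variety $Y$ of dimension $n$ and a curve $L\cong\Aff^1$ in $Y$ such that no birational map $Y\dashrightarrow\PP^n$ is regular at any point of $L$. In particular, $Y$ is not uniformly rational.

If $\operatorname{char}\kk=0$ or $n=3$, there is a smooth projective rational $n$-fold that is not uniformly rational.
\end{mainthm}

Thus Gromov's question has a positive answer exactly in dimensions at most two. The weaker property considered by Bogomolov and B\"ohning already fails for smooth projective threefolds.

The examples are explicit. Fix $n\ge3$ and an integer $e$ not divisible by $\operatorname{char}\kk$, with
\[
e\ge 7(n+1)^2,\qquad\text{and put}\qquad \ell=e^4 .
\]
Let $x,y,z,w,s_1,\dots,s_{n-3}$ be homogeneous coordinates on $\PP^n$. We write $s$ for the list of the $s_i$, which is empty if $n=3$. Put
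\[
F=x^e+yw^{e-1}.
\]
Call a form $G(x,y,z,w,s)$ of degree $e$ \emph{admissible} if
\begin{itemize}
\item[(A1)] the monomials $z^e$ and $w^e$ occur in $G$ with nonzero coefficients;
\item[(A2)] the scheme $\Gamma=\Gamma_G=\{F=G=0\}\subset\PP^n$ is integral of codimension two and has multiplicity at most $e$ at each of its points.
\end{itemize}
Note that $\deg\Gamma=e^2$. By Lemma \ref{adm} below, a general form is admissible, and so is
\begin{equation}\label{fermat}
G=y^e+z^e+w^e+s_1^e+\dots+s_{n-3}^e .
\end{equation}

Let $G$ be admissible. In $\Aff^{n+3}$, with coordinates $x,y,z,w,s,t,u$, consider the equations
\begin{equation}\label{Y}
\begin{aligned}
x&=t^\ell z+yz-tw^2,\\
t&=u\,\bigl(w^{e-1}+zx^{e-1}\bigr),\\
y&=u\,\bigl(G+(w^2-t^{\ell-1}z)\,x^{e-1}\bigr).
\end{aligned}
\end{equation}
They hold on the $u$-axis $L=\{p_c: c\in\kk\}$, where $p_c=(0,\dots,0,c)$. Along $L$, their Jacobian matrix with respect to $(x,t,y)$ is the identity. In the scheme defined by \eqref{Y}, take the open set where this matrix is invertible, and let $Y=Y_G$ be its connected component containing $L$. Then $Y$ is a smooth affine variety of dimension $n$. It carries the rational map
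\[
\pi=(x:y:z:w:s)\colon Y\dashrightarrow\PP^n .
\]

Let $p\in Y$. Since $\OO_{Y,p}$ is factorial, a rational map $\psi\colon Y\dashrightarrow\PP^n$ can be written as $(q_0:\dots:q_n)$ with $q_i\in\OO_{Y,p}$ having no common factor. The tuple is unique up to a unit. Define
\[
\nu_p(\psi)=\min_i\ \ord_p q_i ,
\]
where $\ord_p$ is the order of vanishing at $p$. The map $\psi$ is regular at $p$ if and only if $\nu_p(\psi)=0$. Theorem \ref{A} follows from a rigidity theorem, which says that the abstract local ring $\OO_{Y,p_c}$ remembers the map $\pi$.

\begin{mainthm}\label{B}
Let $G$ be admissible, $Y=Y_G$, and $p=p_c$ with $c\neq0$.
\begin{enumerate}
\item The map $\pi$ is birational and $\nu_p(\pi)=1$. Every birational map $\psi\colon Y\dashrightarrow\PP^n$ with $\nu_p(\psi)\le1$ equals $A\circ\pi$ for some $A\in\PGL_{n+1}(\kk)$.
\item Let $G'$ be another admissible form of degree $e$, and let $c'\ne0$. If $\OO_{Y_G,p_c}\cong\OO_{Y_{G'},p_{c'}}$, then $\Gamma_G$ and $\Gamma_{G'}$ are projectively equivalent.
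\item If $G$ is general, the rings $\OO_{Y,p_c}$, $c\in\kk^*$, are pairwise non-isomorphic, and each has trivial automorphism group.
\end{enumerate}
\end{mainthm}

A positive answer to Gromov's question would have meant that all points of all smooth rational $n$-folds have isomorphic local rings. By (3), a single smooth rational complex threefold can have uncountably many non-isomorphic local rings. By (2), for fixed $n$ such rings depend on arbitrarily many parameters (Remark \ref{moduli}).

Bogomolov and B\"ohning identified the behaviour under blow-downs as the main difficulty in Gromov's question. Part (1) of the next corollary settles it.

\begin{maincor}\label{C}
Let $\kk=\CC$ and $n\ge3$.
\begin{enumerate}
\item There are a smooth projective $n$-fold $X$ and a smooth subvariety $Z\subset X$ such that the blow-up of $X$ along $Z$ is uniformly rational but $X$ is not.
\item There is a smooth projective $n$-fold that is rational and algebraically elliptic but not uniformly rational.
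\item There are uncountably many pairwise non-isomorphic local rings $(R,\mm)$ of points of a smooth rational $n$-fold such that $R[\xi_1,\xi_2]_{(\mm,\xi_1,\xi_2)}\cong\OO_{\Aff^{n+2},0}$ for all of them.
\end{enumerate}
\end{maincor}

\subsection{Idea of the proof}
A birational map $\psi\colon Y\dashrightarrow\PP^n$ differs from $\pi$ by a Cremona transformation, given by forms of some degree $d$. Viewed as functions on $Y$, these forms vanish to order at least $d$ at $p$. If $\psi$ is regular at $p$, all this vanishing must come from divisors through $p$ that are contracted by $\pi$.

The equations \eqref{Y} are designed so that each such divisor maps either onto $\Gamma$ or onto a subvariety of codimension two and enormous degree. Divisors of the second kind can contribute very little. Hence the forms have multiplicity almost $d/e$ along $\Gamma$, and $\Gamma$ takes up almost all of the intersection of two of them. This leaves no room for the point of multiplicity greater than $d/(n+1)$ that every nonlinear Cremona transformation must have.

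The last step is the classical method of Noether, Fano and Iskovskikh--Manin \cite{IM}; see \cite{Pu}. The possible relevance of such methods to Gromov's question is discussed in \cite[\S2]{BB}.

\section{Standard facts on multiplicities}

For a linear system $\MM$ on $\PP^n$ and a subvariety $Z$, let $\mult_Z\MM$ be the minimum of $\mult_ZD$ over $D\in\MM$. We use the following facts from intersection theory \cite[\S8.4, \S12.4]{Fu}.

\begin{itemize}
\item[(M1)] Let $D_1,D_2\subset\PP^n$ be effective divisors of degree $d$ without common component. Then $D_1\cdot D_2$ is an effective cycle of codimension two and degree $d^2$. The coefficient in it of a subvariety $Z$ of codimension two is at least $\mult_ZD_1\cdot\mult_ZD_2$. Its multiplicity at a point $q$ is at least $\mult_qD_1\cdot\mult_qD_2$.
\item[(M2)] The multiplicity at a point of an effective cycle in $\PP^n$ is at most the degree of the cycle.
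\end{itemize}

A \emph{divisor over $\PP^n$} is a prime divisor $E$ on a normal variety equipped with a birational map to $\PP^n$. The map is defined at the generic point of $E$, and the closure $Z_E$ of the image of $E$ is the \emph{centre} of $E$. Let $v_E$ be the order of vanishing along $E$. For an effective divisor $D$ on $\PP^n$, let $v_E(D)$ be the value of $v_E$ on a local equation of $D$ at the generic point of $Z_E$. Put $v_E(\MM)=\min_{D\in\MM}v_E(D)$. The \emph{discrepancy} $a(E)$ is the order along $E$ of the pull-back of a local generator of the canonical sheaf of $\PP^n$.

The next two lemmas are well known. We include the proofs to make clear that they hold in every characteristic.

\begin{lem}\label{disc}
If $\codim Z_E=1$, then $a(E)=0$. If $\codim Z_E\ge2$, then $a(E)>0$ and, for every linear system $\MM$ on $\PP^n$,
\[
v_E(\MM)\le a(E)\,\mult_{Z_E}\MM .
\]
\end{lem}

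\begin{proof}
In the first case the birational map is an isomorphism at the generic point of $E$.

In the second case put $X_0=\PP^n$ and $Z_0=Z_E$. Suppose that the centre $Z_i$ of $v_E$ on $X_i$ has codimension $c_i\ge2$. Shrink $X_i$ around the generic point of $Z_i$ so that $Z_i$ is smooth. Let $X_{i+1}$ be the blow-up of $Z_i$, with exceptional divisor $E_{i+1}$. By a lemma of Zariski, the process stops after some number $r\ge1$ of steps, with $v_E=v_{E_r}$; see \cite[Theorem VI.1.3]{Ko} or \cite[Lemma 2.45]{KM}.

Put $\rho_i=v_E(E_{i+1})\ge1$. Let $D\in\MM$, and let $\mu_i$ be the multiplicity along $Z_i$ of the strict transform of $D$ on $X_i$. The formulas for the pull-back of a divisor and of the canonical class under a smooth blow-up give
\[
v_E(D)=\sum_{i=0}^{r-1}\rho_i\mu_i,\qquad a(E)=\sum_{i=0}^{r-1}\rho_i(c_i-1).
\]
The strict transform of $D$ cuts a divisor of degree $\mu_i$ on a general fibre $\PP^{c_i-1}$ of $E_{i+1}\to Z_i$. Since $Z_{i+1}$ dominates $Z_i$, this gives $\mu_{i+1}\le\mu_i$. Hence $v_E(D)\le\mu_0\,a(E)$.
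\end{proof}

\begin{lem}[Noether--Fano inequality]\label{NF}
Let $\chi\colon\PP^n\dashrightarrow\PP^n$ be a birational map, given by a linear system $\MM$ of degree $d\ge2$ without fixed components. Then $\mult_q\MM>d/(n+1)$ for some point $q\in\PP^n$.
\end{lem}

\begin{proof}
Let $W$ be the normalization of the graph of $\chi$, with projections $f,g\colon W\to\PP^n$, so that $g=\chi\circ f$. Let $E_i$ be the $f$-exceptional prime divisors and let $H$ be a hyperplane. Then
\[
K_W\sim-(n+1)f^*H+\sum_i a(E_i)E_i,\qquad g^*H\sim d\,f^*H-\sum_i v_{E_i}(\MM)E_i .
\]
The morphism $g$ is an isomorphism over the complement of a closed set of codimension at least two. Let $C\subset W$ be the preimage under $g$ of a general line. It lies in the smooth locus of $W$ and is contained in no $E_i$. Moreover $K_W\cdot C=-(n+1)$ and $g^*H\cdot C=1$. Therefore
\[
\sum_i\bigl(d\,a(E_i)-(n+1)v_{E_i}(\MM)\bigr)(E_i\cdot C)
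=\bigl(dK_W+(n+1)g^*H\bigr)\cdot C=(n+1)(1-d)<0 .
\]
So $v_{E_i}(\MM)>a(E_i)\,d/(n+1)$ for some $i$. By Lemma \ref{disc}, any point $q$ of the centre of $E_i$ has the required property.
\end{proof}

\section{Admissible forms}

\begin{lem}\label{adm}
The form \eqref{fermat} is admissible, and so is a general form of degree $e$.
\end{lem}

\begin{proof}
Condition (A1) is clear. The form $F$ is irreducible, being linear in $y$ with coprime coefficients. So $\Gamma$ is a complete intersection of codimension two, and in particular has no embedded components. Put $\Lambda=\{x=w=0\}$. As sets, $\{F=w=0\}=\Lambda$. We claim that in both cases
\begin{itemize}
\item[(i)] $\Gamma\cap\{w\ne0\}$ is smooth and irreducible;
\item[(ii)] $G|_\Lambda$ defines a smooth hypersurface in $\Lambda$.
\end{itemize}
For general $G$ this follows from Bertini's theorems for a very ample linear system, because $\{F=0,\ w\ne0\}\cong\Aff^{n-1}$ is smooth and irreducible of dimension at least two.

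For \eqref{fermat}, (ii) is clear since $e\ne0$ in $\kk$. In the chart $w=1$ we eliminate $y=-x^e$, and $\Gamma$ becomes the hypersurface
\[
z^e+Q(x,s)=0,\qquad Q=1+(-x^e)^e+\sum_i s_i^e .
\]
Both this hypersurface and $\{Q=0\}$ are smooth by the Jacobian criterion. In particular the nonconstant polynomial $Q$ is squarefree, so $z^e+Q$ is irreducible by Eisenstein's criterion. This proves (i).

By (ii), $\Gamma\cap\Lambda$ has codimension three in $\PP^n$. Together with (i), this shows that $\Gamma$ is integral and smooth outside $\Lambda$. Let $q\in\Gamma\cap\Lambda$. By (ii), the dehomogenizations of $G,x,w$ are part of a regular system of parameters at $q$. Since $F\equiv x^e \pmod w$, the restriction of $F$ to the hypersurface $\{G=0\}$, which is smooth at $q$, has order at most $e$ at $q$. Hence $\mult_q\Gamma\le e$.
\end{proof}

The next lemma is not needed for Theorem \ref{A}.

\begin{lem}\label{stab}
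For general $G$, the identity is the only element of $\PGL_{n+1}(\kk)$ preserving $\Gamma_G$.
\end{lem}

\begin{proof}
Let $V$ be the space of forms of degree $e$. For admissible $G$, the homogeneous ideal of the reduced complete intersection $\Gamma_G$ is $(F,G)$. So if $A\in\GL_{n+1}(\kk)$ preserves $\Gamma_G$, then
\begin{equation}\label{eigen}
G\circ A=\lambda G+\mu F\quad\text{for some }\lambda,\mu\in\kk .
\end{equation}
Fix a triple $(A,\lambda,\mu)$ with $A$ not scalar, and put $N=(n+1)^2+3$. For general vectors $b_1,\dots,b_N\in\kk^{n+1}$, the $2N$ points $[b_i]$, $[Ab_i]$ of $\PP^n$ are distinct. Since $2N\le e+1$, the values of a form of degree $e$ at the vectors $b_i$, $Ab_i$ can be prescribed arbitrarily. Hence the $N$ affine linear conditions
\[
G(Ab_i)-\lambda G(b_i)=\mu F(b_i)
\]
on $G$ are independent. So the solutions $G\in V$ of \eqref{eigen} form a set of dimension at most $\dim V-N$. The triples $(A,\lambda,\mu)$ form a variety of dimension $N-1$. Thus a general $G$ satisfies \eqref{eigen} for no such triple.
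\end{proof}

\section{The local geometry of $Y$}

In this section and the next, $G$ is admissible, $p=p_c$ with $c\ne0$, and $R=\OO_{Y,p}$, with maximal ideal $\mm$. Polynomials in $x,y,z,w,s,t,u$ are also regarded as functions on $Y$. Note that $u$ is a unit of $R$. Put
\[
\alpha=w^{e-1}+zx^{e-1},\qquad \beta=G+(w^2-t^{\ell-1}z)x^{e-1},
\]
\[
\Delta=z\beta-w^2\alpha=zG-w^{e+1}-t^{\ell-1}z^2x^{e-1}.
\]
The equations \eqref{Y} read $g_1=g_2=g_3=0$, where
\[
g_1=(x-t^\ell z)-(yz-tw^2),\qquad g_2=t-u\alpha,\qquad g_3=y-u\beta .
\]
Expanding, one finds the polynomial identity
\begin{equation}\label{g0}
g_0:=F-tG=x^{e-1}g_1-\beta g_2+\alpha g_3 .
\end{equation}
Hence the following relations hold on $Y$:
\begin{equation}\label{rel}
F=tG,\qquad x-t^\ell z=yz-tw^2=u\Delta .
\end{equation}

\begin{lem}\label{orders}
The functions $z,w,s,u-c$ form a regular system of parameters of $R$. We have $\ord_pG=e$ and $\ord_p\Delta=e+1$. The three elements $zt$, $G$, $\Delta$ of $R$ are nonzero and pairwise coprime.
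\end{lem}

\begin{proof}
The differentials of $g_1,g_2,g_3$ at $p$ are $dx,dt,dy$. This proves the first assertion and shows that $x,y,t\in\mm^2$.

For $0\neq\varphi\in R$, let $\ini\varphi$ be its initial form in the polynomial ring $\operatorname{gr}_\mm R=\kk[z,w,s,u-c]$. Put $G_0=G(0,0,z,w,s)$. By (A1), $G_0$ is divisible by neither $z$ nor $w$. Using $t=u\alpha$ and $x,y\in\mm^2$, we get
\[
\ini(zt)=c\,zw^{e-1},\qquad \ini G=G_0,\qquad \ini\Delta=zG_0-w^{e+1}.
\]
The third polynomial is also divisible by neither $z$ nor $w$, and a common factor of the second and third divides $w^{e+1}$. So the three initial forms are pairwise coprime. Initial forms are multiplicative, so $zt$, $G$, $\Delta$ are pairwise coprime in $R$.
\end{proof}

Let $x'=x/z$, $y'=y/z$, $w'=w/z$, $s'=s/z$ be the pull-backs under $\pi$ of the affine coordinates on $\{z\ne0\}\subset\PP^n$. By \eqref{rel}, $x'-t^\ell=u\Delta/z$ and $y'-tw'^2=u\Delta/z^2$. On the open set $\{ztu\ne0\}\subset Y$ we have $\alpha=t/u\neq0$, and we obtain
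\begin{align}
t&=\frac{F(x',y',1,w',s')}{G(x',y',1,w',s')} &&\text{where }G\ne0,\label{ft}\\
z&=\frac{x'-t^\ell}{y'-tw'^2} &&\text{where }\Delta\ne0,\label{fz}\\
(x,y,w,s)&=z\cdot(x',y',w',s'),\qquad u=\frac{t}{w^{e-1}+zx^{e-1}}. \label{fu}
\end{align}

\begin{lem}\label{bir}
The map $\pi$ is birational, and $\nu_p(\pi)=1$.
\end{lem}

\begin{proof}
By Lemma \ref{orders}, the formulas \eqref{ft}--\eqref{fu} hold in $\kk(Y)$. So this field, of transcendence degree $n$, is generated by the $n$ functions $x',y',w',s'$. The components $x,y,z,w,s$ of $\pi$ lie in $\mm$, and $z,w$ are coprime of order one. Hence $\nu_p(\pi)=1$.
\end{proof}

Using $\pi$, we regard each prime divisor $E\subset Y$ through $p$ as a divisor over $\PP^n$. At least one of $z,w$ does not vanish identically on $E$. So for a nonzero form $P$, the number $v_E(\{P=0\})$ is the order along $E$ of the function $P(x,y,z,w,s)\in R$.

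\begin{lem}\label{jac}
For every prime divisor $E\subset Y$ through $p$,
\[
a(E)=v_E(G)+v_E(\Delta).
\]
\end{lem}

\begin{proof}
Let $\theta=x\partial_x+y\partial_y+z\partial_z+w\partial_w+\sum_i s_i\partial_{s_i}$, and put
\[
\Omega=\iota_\theta(dx\wedge dy\wedge dz\wedge dw\wedge ds_1\wedge\dots\wedge ds_{n-3}).
\]
The forms $\Omega/z^{n+1}$ and $\Omega/w^{n+1}$ generate the canonical sheaf of $\PP^n$ on the charts $z\ne0$ and $w\ne0$. Hence $a(E)$ is the order along $E$ of the $n$-form $\Omega|_Y$.

Let $\mathrm{vol}$ be the standard volume form of $\Aff^{n+3}$. The canonical sheaf of $Y$ is generated by the residue form $\omega_Y$, characterized by $\omega_Y\wedge dg_1\wedge dg_2\wedge dg_3=\mathrm{vol}$ along $Y$. For a polynomial $g$, write $\nabla g$ for the row vector $(\theta g,\partial_tg,\partial_ug)$ restricted to $Y$. Since $\Omega=\pm\iota_\theta\iota_{\partial_t}\iota_{\partial_u}\mathrm{vol}$, we have
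\[
\Omega|_Y=\pm J\,\omega_Y,\qquad J=\det(\nabla g_1,\nabla g_2,\nabla g_3).
\]
By \eqref{g0}, $\nabla g_0=x^{e-1}\nabla g_1-\beta\nabla g_2+\alpha\nabla g_3$. On $Y$ we have $\theta g_0=eg_0=0$ and, by \eqref{rel},
\[
\theta g_1=(x-t^\ell z)-2(yz-tw^2)=-u\Delta .
\]
Therefore
\[
\alpha J=\det(\nabla g_1,\nabla g_2,\nabla g_0)
=\det\begin{pmatrix}-u\Delta&*&0\\ {*}&*&-\alpha\\ 0&-G&0\end{pmatrix}
=\alpha\,uG\Delta .
\]
Since $\alpha\ne0$ in $R$, we get $J=uG\Delta$. As $u$ is a unit of $R$, the lemma follows.
\end{proof}

\begin{lem}\label{centres}
Let $E\subset Y$ be a prime divisor through $p$. Exactly one of the following holds.
\begin{itemize}
\item[(a)] $v_E(G)=v_E(\Delta)=0$, and $Z_E$ is a hypersurface.
\item[(b)] $v_E(G)>0=v_E(\Delta)$, and $Z_E=\Gamma$.
\item[(c)] $v_E(\Delta)>0=v_E(G)$, and $Z_E\ne\Gamma$ has codimension two and degree at least $\ell$.
\end{itemize}
Types \textup{(b)} and \textup{(c)} both occur.
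\end{lem}

\begin{proof}
By Lemma \ref{orders}, $G$ and $\Delta$ are coprime nonunits of $R$. So the three conditions on $v_E(G)$ and $v_E(\Delta)$ exhaust all cases, and the last two occur. By Lemmas \ref{disc} and \ref{jac}, $Z:=Z_E$ is a hypersurface in the first case, and $\dim Z\le n-2$ in the other two. In those two cases $ztu$ does not vanish identically on $E$, by Lemma \ref{orders}. Thus $\kk(Z)$ is the subfield of $\kk(E)$ generated by $x',y',w',s'$, and \eqref{fu} holds in $\kk(E)$.

Suppose that $v_E(G)>0$. Then $F=tG$ also vanishes on $E$, so $Z\subset\Gamma$. Since $\Delta|_E\ne0$, formulas \eqref{fz} and \eqref{fu} give $\kk(E)=\kk(Z)(t)$. Hence $\dim Z\ge n-2$. As $\Gamma$ is irreducible, $Z=\Gamma$.

Suppose that $v_E(\Delta)>0$. Since $G|_E\ne0$, we have $Z\not\subset\Gamma$, and \eqref{ft} shows that $t|_E\in\kk(Z)$. By \eqref{fu}, $\kk(E)=\kk(Z)(z)$. Hence $\dim Z=n-2$. The function $t|_E$ is not constant, because it vanishes at $p$ but not identically. By \eqref{rel},
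\[
x/z=t^\ell\quad\text{in }\kk(Z).
\]
Let $\widetilde Z$ be the normalization of the projective variety $Z$, and let $H$ be the pull-back of the hyperplane class, which is ample. The nonconstant rational function $t$ has a zero along some prime divisor $B\subset\widetilde Z$. So the hyperplane $\{x=0\}$, which does not contain $Z$, pulls back to an effective divisor containing $B$ with multiplicity at least $\ell$. Therefore
\[
\deg Z=H^{n-2}\ge\ell\,(H^{n-3}\cdot B)\ge\ell .\qedhere
\]
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{B}(1)]
The assertions about $\pi$ are Lemma \ref{bir}. Let $\psi\colon Y\dashrightarrow\PP^n$ be birational with $\nu_p(\psi)\le1$. Write
\[
\chi=\psi\circ\pi^{-1}=(P_0:\dots:P_n),
\]
where the $P_i$ are forms of degree $d$ without common factor. Let $\MM$ be the linear system they span. We must show that $d=1$. Suppose that $d\ge2$.

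Put $m=\mult_\Gamma\MM$. Among the finitely many centres of divisors of type (c) in Lemma \ref{centres}, choose one, $Z'$, for which $m'=\mult_{Z'}\MM$ is largest.

\smallskip
\emph{Step 1: a local inequality.} Let $h\in R$ be the greatest common divisor of the functions $P_i(x,y,z,w,s)$. Each of these lies in $\mm^d$, and $\psi=(P_0/h:\dots:P_n/h)$. Since $\nu_p(\psi)\le1$, we get $\ord_ph\ge d-1$.

Let $E\subset Y$ be a prime divisor through $p$. Then $v_E(h)=v_E(\MM)$. If $E$ is of type (a), this number is zero, because $\MM$ has no fixed components. If $E$ is of type (b) or (c), Lemmas \ref{disc} and \ref{jac} bound it by $m\,v_E(G)$ or $m'\,v_E(\Delta)$ respectively. Hence $h$ divides $G^m\Delta^{m'}$ in the factorial ring $R$. Taking orders at $p$ and using Lemma \ref{orders}, we obtain
\begin{equation}\label{key}
d-1\le e\,m+(e+1)\,m' .
\end{equation}

\smallskip
\emph{Step 2: $\Gamma$ takes up almost all of the self-intersection of $\MM$.} Choose $D_1,D_2\in\MM$ without common component. Write
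\[
D_1\cdot D_2=\kappa\,\Gamma+T,
\]
where $T$ is an effective cycle not having $\Gamma$ as a component. By (M1) and Lemma \ref{centres}(c),
\begin{equation}\label{bezout}
\kappa e^2+\deg T=d^2,\qquad \kappa\ge m^2,\qquad \deg T\ge m'^2\deg Z'\ge e^4m'^2 .
\end{equation}
Since $d\ge2$, \eqref{key} shows that one of the integers $m,m'$ is positive. So \eqref{bezout} gives $d\ge e$. It also gives $m'\le d/e^2$. Substituting in \eqref{key}, we find
\[
em\ \ge\ d-1-\frac{(e+1)d}{e^2}\ \ge\ d-\frac de-\frac{2d}e\ =\ d\Bigl(1-\frac3e\Bigr).
\]
Using \eqref{bezout} again,
\begin{equation}\label{small}
\deg T\le d^2-e^2m^2\le\frac{6d^2}{e},\qquad \kappa\le\frac{d^2}{e^2}.
\end{equation}

\smallskip
\emph{Step 3: all multiplicities of $\MM$ are small.} Let $q\in\PP^n$ be any point. By (M1), (M2), (A2) and \eqref{small},
\[
(\mult_q\MM)^2\le\kappa\,\mult_q\Gamma+\mult_qT
\le\frac{d^2}{e^2}\cdot e+\frac{6d^2}e=\frac{7d^2}{e}\le\frac{d^2}{(n+1)^2}.
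\]
This contradicts Lemma \ref{NF}. Hence $d=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2) and (3)]
Put $Y'=Y_{G'}$ and $p'=p_{c'}\in Y'$, and let $\pi'\colon Y'\dashrightarrow\PP^n$ be the corresponding map. An isomorphism $\OO_{Y',p'}\to\OO_{Y,p}$ is induced by a birational map $f\colon Y\dashrightarrow Y'$ that is a local isomorphism at $p$ and sends $p$ to $p'$. Then $\nu_p(\pi'\circ f)=\nu_{p'}(\pi')=1$. By part (1),
\[
\pi'\circ f=A\circ\pi\quad\text{for some }A\in\PGL_{n+1}(\kk).
\]
The map $f$ matches the prime divisors through $p$ with those through $p'$, and $A$ matches their centres. By Lemma \ref{centres}, $\Gamma_G$ is the only centre of a divisor through $p$ that has codimension two and degree less than $\ell$. The same holds for $\Gamma_{G'}$ and $p'$. Hence $A(\Gamma_G)=\Gamma_{G'}$, which proves (2).

If $G'=G$ is general, then $A$ is the identity by Lemma \ref{stab}. So $f$ is the identity of $Y$. Thus $c=c'$, and the given isomorphism is the identity. This proves (3).
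\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $Y=Y_G$ with $G$ admissible (Lemma \ref{adm}). It is smooth, affine and rational. Suppose that a birational map $\psi\colon Y\dashrightarrow\PP^n$ is regular at some point of $L$. Its domain of definition is open, so it is regular at $p=p_c$ for some $c\ne0$. Then $\nu_p(\psi)=0$. By Theorem \ref{B}(1), $\psi=A\circ\pi$, and so $\nu_p(\psi)=1$. This is a contradiction.

If $\operatorname{char}\kk=0$ \cite{Hi} or $n=3$ \cite{CP}, a projective closure of $Y$ has a projective resolution of singularities that is an isomorphism over the smooth locus. This resolution is a smooth projective rational variety containing $Y$ as an open subset. It is therefore not uniformly rational.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $\overline Y$ be a smooth projective rational $n$-fold that is not uniformly rational.

(1) By the weak factorization theorem \cite{AKMW}, there are smooth projective varieties $\PP^n=X_0,X_1,\dots,X_r=\overline Y$ such that, of any two consecutive ones, one is the blow-up of the other along a smooth subvariety. Let $X_i$ be the first that is not uniformly rational. The blow-up of a uniformly rational variety along a smooth subvariety is uniformly rational \cite[Proposition 2.6]{BB}. So $X_{i-1}$ must be a blow-up of $X_i$, and we take $X=X_i$.

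(2) Every smooth complex projective rational variety is algebraically elliptic \cite{Ba1}. This applies to $\overline Y$.

(3) Take the rings of Theorem \ref{B}(3). Since $Y$ is smooth and rational, $Y\times\Aff^2$ is uniformly rational by \cite{Ba2}. So its local ring at each point $(p_c,0)$ is isomorphic to $\OO_{\Aff^{n+2},0}$.
\end{proof}

\begin{rem}\label{moduli}
The variety $\Gamma_G$ determines the two-dimensional space spanned by $F$ and $G$. By Theorem \ref{B}(2), the admissible forms that give a fixed local ring therefore lie in a subset of dimension at most $\dim\PGL_{n+1}+2=(n+1)^2+1$. The space of all forms of degree $e$ has dimension $\binom{n+e}{n}$, which tends to infinity with $e$. In this sense the local rings of smooth rational $n$-folds have arbitrarily many moduli.
\end{rem}

\begin{rem}
For the form \eqref{fermat}, the variety $Y$, the point $p_1$, the map $\pi$ and its inverse are defined over the prime field. Hence smooth rational varieties that are not uniformly rational exist over every field, in every dimension $n\ge3$. Over $\mathbb Q$ and for $n=3$, one may take $e=112$. We have not tried to minimize $e$ or $\ell$.
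\end{rem}

\end{document}
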